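# Wilson's conjecture and rational curves on Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Wilson's conjecture that a Calabi–Yau threefold with positive second Chern class has a rational polyhedral nef cone. We also prove that every Calabi–Yau threefold of Picard number at least two contains a rational curve.

## 1. Introduction

Throughout, $X$ is a *Calabi–Yau threefold*: a smooth, simply connected, complex projective threefold with $K_X\sim0$. The linear form $c_2=c_2(X)$ on $V=N^1(X)_{\mathbb R}$ is nonzero (Yau) and is nonnegative on the nef cone (Miyaoka).

**Theorem A.** *If $c_2\cdot D>0$ for every nonzero nef class $D\in V$, then $\operatorname{Nef}(X)$ is spanned by finitely many semiample divisors.*

*More generally, suppose that $\operatorname{Aut}(X)$ acts on $V$ through a finite group. Then, near every nef class $D$ with $c_2\cdot D>0$, the nef cone coincides with a cone spanned by finitely many semiample divisors.*

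**Corollary.** *If $\rho(X)=2$, both boundary rays of $\operatorname{Nef}(X)$ are rational.*

**Theorem B.** *If $\rho(X)\ge2$, then $X$ contains a rational curve.*

**Previous results.** The first assertion of Theorem A is a conjecture of Wilson from 1994 [W2]; see also [Kü]. The nef cone was known to be locally rational polyhedral near *big* classes (Kawamata, Wilson; see [K]). The difficulty lies at the real nef classes with $D^3=0$. Oguiso and Peternell [OP] studied the finiteness of fibrations when $c_2$ is positive, and Kühnel [Kü] verified the conjecture for certain hypersurfaces with $\rho=2$. For $\rho=2$, Oguiso [O2] proved that $\operatorname{Aut}(X)$ is finite, but the rationality of the nef cone remained open.

Rational curves were known to exist for $\rho>19$ (Wilson [W1]) and then for $\rho>13$ (Heath-Brown and Wilson [HW]). Oguiso [O1] conjectured that they exist whenever $X$ has a nonzero nef non-ample divisor. This was proved for $\rho>4$ by Diverio and Ferretti [DF], and for $c_3\ne0$ by Liu and Svaldi [LS]. Theorem B proves Oguiso's conjecture, and does not need such a divisor. The case $\rho=1$ is not treated here.

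**Method.** Serebrennikov [S1, S2] combines boundedness with constructibility to show that bounded data on the minimal models of a *fixed* Calabi–Yau variety are finite up to birational automorphisms. A precursor for threefolds is due to Szendrői [Sz]. We apply this idea to elliptic fibrations together with polarizations of their bases (§5). It lets us move classes of large volume and small fibre degree into a single polyhedral cone (§6).

In §§3–4 we show that a nef class with $D^3=0$ and $c_2\cdot D>0$ is, up to scaling, a limit of such classes. This part already gives Theorem B. It uses Diophantine approximation in the spirit of [HW], Okounkov's count of leading monomials, and the differentiation method of [EKL]. The principle that small Seshadri constants produce fibrations is due to Nakamaye and to Hwang and Keum [HK].

## 2. Conventions and quoted results

A *model* is a minimal model $Y$ of $X$ together with a birational map $X\dashrightarrow Y$. Models are smooth and isomorphic in codimension one. Thus $N^1(Y)_{\mathbb R}=V$, and $\operatorname{Bir}(X)$ acts on $V$ preserving volumes. A class is *movable* if it lies in the closed movable cone. An *effective polyhedral cone* is a cone spanned by finitely many effective divisors.

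A *fibration* is a contraction $\pi:Y\to S$ of a model with $\dim S\in\{1,2\}$. If $\dim S=1$, then $S=\mathbb P^1$ and the general fibre is a K3 or abelian surface. If $\dim S=2$, then $\pi$ is *elliptic*, and we call the class $\gamma\in V^*$ of its general fibre an *elliptic class*. In that case $(S,\Delta)$ is klt with $K_S+\Delta\sim_{\mathbb Q}0$ for some $\Delta$, by the canonical bundle formula. In particular $S$ is $\mathbb Q$-factorial.

For an ample real class $M$, put $\varepsilon(M)=\sup_{y\in X}\varepsilon(M,y)$, where $\varepsilon(M,y)$ is the Seshadri constant.

The product of a movable, an effective and a nef class is nonnegative. For $P,Q$ nef and $E$ pseudoeffective, we have the Hodge-type inequality and Siu's criterion [La]:
$$\operatorname{vol}(E)^{1/3}(P^3)^{2/3}\le E\cdot P^2, \tag{1}$$
$$P^3>3P^2\cdot Q\ \Longrightarrow\ P-Q\text{ is big}. \tag{2}$$
By passing to a common resolution, (2) also holds when $Q$ is nef on another model.

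We use the following results.

**(R1)** [KMM, SC] An effective movable class is semiample on some model, and effective nef classes are semiample. An effective polyhedral cone $\Pi$ meets the ample cones of only finitely many models, and each $\Pi\cap\operatorname{Nef}(Y)$ is rational polyhedral. Given a fibration over $S$, finitely many models over $S$ suffice to make all relatively movable classes in $\Pi$ relatively nef.

**(R2)** [S1, Theorem 4.3] Big movable integral classes of a given volume form finitely many $\operatorname{Bir}(X)$-orbits.

**(R3)** [FHS], building on [G]. Elliptic fibrations $Y\to S$ of Calabi–Yau threefolds form a bounded family. In particular, there is $v_0$ such that $S$ has a very ample divisor of square at most $v_0$, and $Y$ has a relatively ample divisor of fibre degree at most $v_0$.

**(R4)** [JJZ, Theorem 1.4], together with (R3). Fix $v$. Let $\pi:Y\to S$ be elliptic and let $A$ be a general very ample divisor on $S$ with $A^2\le v$. Then the pairs $(Y,\pi^*A)$ are log bounded in codimension one. That is, $Y$ is isomorphic in codimension one to a normal projective variety with a very ample divisor $H'$ for which $H'^3$ and $H'^2\cdot\pi^*A$ are bounded in terms of $v$.

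**(R5)** [T] For a projective klt surface pair with $K_S+\Delta\sim_{\mathbb Q}0$, the group $\operatorname{Aut}(S,\Delta)$ has a rational polyhedral fundamental domain on the effective nef cone.

**(R6)** [Li], extending [K]. For a fibration $Y\to S$, there is a rational polyhedral cone in the closed relative movable cone whose $\operatorname{Bir}(Y/S)$-translates cover the convex hull of the rational points of that cone.

**(R7)** [P, O1] If $X$ has a nonzero effective non-ample divisor, then it contains a rational curve.

**Lemma 1.** *Let $C$ be a general member of a covering family of irreducible curves on a model. If $N\cdot C=0$ for a movable divisor $N$ with $\kappa(N)\ge2$, then $[C]$ is an elliptic class.*

*Proof.* The divisor $N$ is not big, so it defines an elliptic fibration on some model. Ratios of sections of multiples of $N$ are constant on $C$. Hence $C$ is the birational transform of a general fibre. That fibre avoids the locus, of dimension at most one, where the two models differ. ∎

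## 3. Positive $c_2$ forces small Seshadri constants

**Lemma 2.** *If $L$ is an integral divisor and $A$ is an ample real class with $\varepsilon(A)>3$, then $6h^0(L)\le\operatorname{vol}(L+A)$.*

*Proof.* Decreasing $A$ slightly, assume that it is rational. Choose $y$ with $\varepsilon(A,y)>3$ and local coordinates at $y$. To a nonzero section $s$ attach the exponent $\nu(s)\in\mathbb N^3$ of its lowest monomial in the graded lexicographic order. The number of exponents that occur for a line bundle equals its $h^0$.

For $k$ large and divisible, $kA$ generates $3k$-jets at $y$. So every element of $\{0,\dots,k-1\}^3$ is $\nu(t)$ for a section $t$ of $kA$. The products $s^kt$, with $s\in H^0(L)$, realize $k^3h^0(L)$ distinct exponents. Thus $h^0(k(L+A))\ge k^3h^0(L)$. ∎

**Proposition 3.** *Let $D$ be nef with $D^3=0$ and $c:=c_2\cdot D>0$. Fix an ample divisor $H$ and put $d=D^2H$. There are real numbers $x_i\to\infty$ such that the classes*
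$$M_i=\begin{cases}x_iD+H&\text{if }d=0,\\ x_iD+x_i^{-1}H&\text{if }d>0\end{cases}$$
*have bounded $\varepsilon(M_i)$. Moreover $M_i^3/x_i$ tends to a positive limit.*

*Proof.* The last assertion follows by expanding $M_i^3$.

**Case $d=0$.** Here $D^2\equiv0$. Take $x_i=i$, and choose integral classes $L_i$ such that $L_i-iD$ stays in a compact subset of the ample cone. Suppose that $\varepsilon(M_i)\to\infty$ along a subsequence, and put $A_i=4M_i/\varepsilon(M_i)$. Kodaira vanishing, Riemann–Roch and Lemma 2 give
$$L_i^3+\tfrac12c_2\cdot L_i=6h^0(L_i)\le(L_i+A_i)^3=L_i^3+o(i).$$
This contradicts $c_2\cdot L_i=ci+O(1)$.

**Case $d>0$.** Choose a complement $U$ to $\mathbb RD$ in $\{e\in V:D^2e=0\}$. Write classes as $xD+u+\delta H$ with $u\in U$, and use the norm $\max(|x|,|u|,|\delta|)$. Fix $0<\eta<1$ so small that $6d\eta\le c/8$, and $3|Du^2|\le c/8$ whenever $|u|\le\eta$.

*Step 1. There are integral classes $L_i=x_iD+u_i+\delta_iH$ with*
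$$x_i\to\infty,\qquad |u_i|\le\eta,\qquad x_i\delta_i\to\tau\in[0,\infty).$$

If the ray of $D$ is rational, take multiples of an integral class on it. Otherwise let $\Lambda_T$ be the image of the integral lattice under $(x,u,\delta)\mapsto(x/T,u,T\delta)$. These lattices have constant covolume.

Suppose that $\Lambda_{T_i}$ contains nonzero vectors tending to $0$ for some $T_i\to\infty$. The corresponding integral classes have $u_i,\delta_i,x_i\delta_i\to0$, and we may take $x_i\ge0$. Since the ray of $D$ is irrational, $x_i\to\infty$, as required.

Otherwise Mahler's compactness theorem gives $T_i\to\infty$ such that $\Lambda_{T_i}$ converges to a lattice $\Lambda$. By Dirichlet's theorem, $\Lambda$ has a point within $\eta/2$ of $(m,0,m)$ for some integer $m\ge1$. Approximating it by points of $\Lambda_{T_i}$ gives the $L_i$.

*Step 2. The numbers $h^2(L_i)$ are bounded.*

We have $L_i=x_iD+O(1)$. Choose a smooth ample surface $Z$ such that all $L_i+Z$ are ample. The restriction sequence and Kodaira vanishing give
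$$h^2(X,L_i)\le h^1(Z,K_Z+L_i|_Z).$$

The class $D|_Z$ is nef and big. Write it as $A_0+E_0$, with $A_0$ ample and $E_0$ an effective $\mathbb Q$-divisor. Fix $m$ large and divisible, and put $E=mE_0$. Then
$$L_i|_Z-E=(x_i-m)D|_Z+mA_0+O(1)$$
is ample for large $i$. Hence $h^1(Z,K_Z+L_i|_Z)\le h^1(E,(K_Z+L_i)|_E)$. The right side is bounded, because $E$ is fixed and the degrees of $L_i$ on its components are bounded below.

*Step 3. Comparison with the volume.*

We have $L_i^3=3dx_i^2\delta_i+3x_iDu_i^2+O(1)$. Riemann–Roch and Step 2 give
$$6h^0(L_i)\ge L_i^3+\tfrac12c_2\cdot L_i-O(1)\ge(3d\tau+3c/8)x_i+o(x_i). \tag{3}$$

Suppose that $\varepsilon(M_i)\to\infty$ along a subsequence, and put $A_i=4M_i/\varepsilon(M_i)$. Then
$$L_i+A_i=(1+o(1))x_iD+u_i+(\tau+o(1))x_i^{-1}H.$$
Set $\sigma=\max(\tau,\eta)$ and $P_i=x_iD+\sigma x_i^{-1}H$. This class is ample, and
$$P_i^3=3d\sigma x_i+o(x_i),\qquad (L_i+A_i)P_i^2=d(2\sigma+\tau)x_i+o(x_i).$$
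By (1), $\operatorname{vol}(L_i+A_i)\le3d\sigma x_i+o(x_i)$. Lemma 2 and (3) now give $3c/8\le3d(\sigma-\tau)\le c/8$, a contradiction. ∎

## 4. Small Seshadri constants force fibrations

**Proposition 4.** *Let $M$ be an ample real class with $\varepsilon(M)<a$ and $M^3>216a^3$. Then one of the following holds.*

1. *There is a nonzero effective movable integral class $N$ with $M^2N\le108a^2$.*
2. *There is an elliptic class $\gamma$ with $M\cdot\gamma<2a$.*

*Proof.* Replace $M$ by a rational class $M'$ such that $M-M'$ and $2M'-M$ are ample. It then suffices to treat rational $M$ with $M^3>27a^3$, and to obtain the bounds $27a^2$ and $a$.

Let $K$ be an algebraically closed field of infinite transcendence degree over $\mathbb C$. For a complex variety $W$, call a subvariety of $W_K$ *moving* if its image in $W$ is dense. A moving subvariety of positive dimension contains infinitely many moving $K$-points. Since the Hilbert scheme has countably many components, every moving point $y\in X(K)$ lies on an irreducible curve $C_y$ with $M\cdot C_y<a\operatorname{mult}_yC_y$.

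For a moving point $x$, let $B_x(\alpha)\subset X_K$ be the common zero locus of all sections of integral multiples $kM$ that vanish to order at least $k\alpha$ at $x$.

*Step 1. If $Z\subset B_x(\alpha)$ is a moving subvariety and $s\in H^0(X_K,kM)$ has order at least $k(\alpha+\beta)$ at $x$, then $s$ has order at least $k\beta$ at every point of $Z$.*

This is the argument of [EKL]. Assume $s\neq0$. Spread out $s,x,Z$ over a smooth affine variety $T$, obtaining $\mathcal Z\subset X\times T$. Let $q$ be the order of $s$ along $\mathcal Z$. Since $\mathcal Z$ dominates $X$, the tangent directions of $T$ span its normal space at a general point. So some derivative $\partial s$ of order $q$ in these directions does not vanish on $\mathcal Z$.

This derivative is again a section of $kM$, and it has order at least $k(\alpha+\beta)-q$ at $x$. Since $Z\subset B_x(\alpha)$, that number is less than $k\alpha$. Thus $q>k\beta$.

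*Step 2. Suppose that some $B_x(2a)$ contains a moving surface $N$.*

The class of $N$ in $\operatorname{Pic}(X_K)=\operatorname{Pic}(X)$ is effective and movable. By Step 1, sections of $kM$ of order at least $3ak$ at $x$ have order at least $ak$ along $N$. Counting conditions at $x$ gives $\operatorname{vol}(M-aN)\ge M^3-27a^3$. By (1),
$$M^3-aM^2N\ge M^3\left(1-27a^3/M^3\right)^{1/3}\ge M^3-27a^3 .$$
So the first alternative holds.

From now on, assume that no $B_x(2a)$ contains a moving surface. Each $B_x(2a)$ then contains only finitely many moving curves.

*Step 3. $X$ is covered by curves of degree less than $a$.*

Step 1 with $\alpha=\beta=a$, together with Bézout's theorem, gives:

> $(*)$ If $x$ is moving, $M\cdot C<a\operatorname{mult}_xC$, and $M\cdot C'<a\operatorname{mult}_yC'$ for some $y\in C$, then $C'\subset B_x(2a)$.

Apply this to $C=C_x$ and $C'=C_y$, as $y$ runs over the moving smooth points of $C$. Only finitely many curves $C_y$ occur. One of them therefore meets $C$ in infinitely many points, so it equals $C$. Hence $M\cdot C<a$.

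Spread out $C$, cut the parameter space down to a surface, and resolve. We obtain a generically finite surjection $e:\widetilde X\to X$ and a morphism $g:\widetilde X\to T$ onto a surface, with $\widetilde X$ and $T$ smooth and projective. The general fibres of $g$ are irreducible and map birationally to curves $C_t$ of degree less than $a$.

*Step 4. These curves have elliptic class.*

Fix a moving point $t\in T(K)$ and put $\Theta=g(e^{-1}C_t)$. By $(*)$, only finitely many moving curves of degree less than $a$ meet $C_t$. Each equals $C_{t'}$ for only finitely many moving $t'$, because $e$ is finite over moving points. Thus $\Theta$ contains no moving curve.

Let $Z\subset X$ be the locus over which $e$ is not finite, so $\dim Z\le1$. Suppose that $C_t$ meets $Z_K$. Then some point $z\in g^{-1}(t)$ lies on a component $E$ of $e^{-1}(Z)$. This component dominates $T$, so it is a surface, finite over $t$. The fibre of $E_K\to Z_K$ contains a curve through $z$. Its image under $g$ is a curve in $\Theta$ through $t$, hence a moving curve. This is a contradiction.

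So $e$ is finite and flat over a neighbourhood of $C_t$. Every component of $e^{-1}C_t$ therefore dominates $C_t$ and is moving. Its image in $\Theta$ is moving, so it is a point. Thus $\Theta$ is finite.

For a general very ample divisor $A$ on $T$, the divisor $N=e_*g^*A$ is movable and disjoint from $C_t$. Since $e^*N\ge g^*A$, we have $\kappa(N)\ge2$. Lemma 1 gives the second alternative. ∎

**Proof of Theorem B.** As $\rho\ge2$, the boundary of the nef cone spans $V$. So it contains a class $D$ with $c_2\cdot D>0$. By (R7), it suffices to find a nonzero effective non-ample divisor.

If $D$ is big, take a multiple of a nearby rational class that is not nef. Otherwise apply Proposition 4 to the classes $M_i$ of Proposition 3, with $a$ fixed and $i$ large. An elliptic class provides a nonzero effective non-big divisor. In the other alternative, $N$ cannot be ample, since (1) would give $(M_i^3)^{2/3}\le108a^2$. ∎

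## 5. Finiteness of polarized elliptic fibrations

**Proposition 5.**

1. *There are finitely many $\operatorname{Bir}(X)$-orbits of elliptic classes.*
2. *Let $\pi:Y\to S$ be elliptic, and let $G\subset\operatorname{Bir}(X)$ consist of the maps that descend to automorphisms of $S$. There is an effective polyhedral cone $\Sigma\subset N^1(S)_{\mathbb R}$ whose $G$-translates cover the big cone of $S$.*

*Proof.* Fix $v$. Consider all classes $N=\pi^*A$, where $\pi$ is an elliptic fibration of any model and $A$ is very ample with $A^2\le v$. We claim that they form finitely many $\operatorname{Bir}(X)$-orbits.

The divisor $H'$ in (R4) defines a big movable integral class on $X$, whose volume $H'^3$ is a bounded integer. By (R2), after applying an element of $\operatorname{Bir}(X)$, this class belongs to a fixed finite set. By (2), $mH'-N$ is big for some $m$ depending only on $v$. Since $N$ is effective, it lies in a bounded subset of the lattice. This proves the claim.

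The class $\pi^*A$ determines the elliptic class of $\pi$. So (1) of the proposition follows by taking $v=v_0$ from (R3).

For the second assertion, fix a very ample $A$ on $S$, and apply the claim to the classes $\pi^*h^*A$ with $h\in\operatorname{Aut}(S)$. A birational map carrying one of them to another identifies their section rings, so it lies in $G$. Thus $G$ has finitely many orbits on $\operatorname{Aut}(S)\cdot A$. By the Hodge index theorem, $A$ has finite stabilizer in the isometry group of the lattice $N^1(S)$. Hence the image of $G$ in that group has finite index in the image of $\operatorname{Aut}(S)$.

It therefore suffices to find $\Sigma$ for the group $\operatorname{Aut}(S)$. Take the fundamental domain in (R5), and adjoin all irreducible curves orthogonal to some big class in it. There are finitely many such curves for each of its finitely many faces. By Zariski decomposition, the translates of the resulting cone cover the big cone. ∎

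## 6. Classes of large volume with small fibres

Call a fibration $Y\to S$ *good* if $S=\mathbb P^1$, or if $S$ is a surface and no divisor of $Y$ maps to a point.

**Lemma 6.** *Every elliptic class is the fibre class of a good fibration.*

*Proof.* Choose $\pi:Y\to S$ with the given fibre class and with $\rho(S)$ maximal. Suppose that a divisor maps to $p\in S$. For a general hyperplane section $A$ through $p$, write $\pi^*A=N+E$, where $N$ is movable and $E\ne0$ is effective and lies over $p$.

After flops over $S$, the class $N$ is relatively semiample. So it is pulled back from a surface $S'$ with a birational morphism to $S$. By maximality and $\mathbb Q$-factoriality, $S'=S$. Thus the class of $E$ is pulled back from $S$, and $E^2H=0$ for a general very ample surface $H\subset Y$. But $E|_H$ is nonzero and is contracted by the generically finite map $H\to S$, so $E^2H<0$. ∎

**Lemma 7.** *Let $\pi:Y\to S$ be good, with generic fibre $Y_\eta$. There are effective divisors $P_1,\dots,P_r$ with nonzero nef restrictions $p_j$ to $Y_\eta$, and a constant $C$, with the following property. For every big movable class $M$, some $g\in\operatorname{Bir}(Y/S)$ satisfies*
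$$gM=\sum a_jP_j+E+\pi^*B,\qquad a_j\ge0, \tag{4}$$
*where $B\in N^1(S)_{\mathbb R}$, and $E$ is effective, is supported on a fixed vertical divisor, and has coefficients at most $C\sum a_j$.*

*Proof.* A rational nef class on $Y_\eta$ is numerically equivalent to an effective $\mathbb Q$-divisor. This follows from Riemann–Roch, except for isotropic classes on a torsor under an abelian surface. Those are proportional to the fibre of the quotient by an elliptic subgroup. Restricting (R6) to $Y_\eta$, we therefore find nonzero nef effective divisors $p_j$ such that, after moving $M$,
$$M|_{Y_\eta}\equiv p:=\sum a_jp_j,\qquad a_j\ge0 .$$

We need equality in $\operatorname{Pic}(Y_\eta)_{\mathbb R}$. For K3 fibres this is automatic. Otherwise $Y_\eta$ is a torsor under an abelian variety $J$, and we use translations as in [K]. The big class $p$ is then ample. So $\tau\mapsto t_\tau^*p-p$ extends linearly to an isomorphism
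$$\varphi_p:J(\eta)\otimes\mathbb R\to\operatorname{Pic}^0(Y_\eta)\otimes\mathbb R .$$
These spaces are finite-dimensional, because $\operatorname{Pic}(Y)$ surjects onto $\operatorname{Pic}(Y_\eta)$.

Fix a basis of the source consisting of points of $J(\eta)$, and write $M|_{Y_\eta}=p+\varphi_p(\tau)$. Pulling back by $t_{\tau_0}$ replaces $\tau$ by $\tau+\tau_0$, so we may assume that $\tau$ lies in the unit cube. Then $M|_{Y_\eta}$ is a convex combination of the $t_\sigma^*p$, where $\sigma$ runs over the vertices of the cube. Enlarging our list to include the $t_\sigma^*p_j$ gives the required equality.

Let $P_j$ be the closure of $p_j$. Then $gM-\sum a_jP_j$ is the class of a vertical $\mathbb R$-divisor. Since $\pi$ is good, we can write this divisor as $E+\pi^*B$, where $E$ is effective and omits a component over each prime divisor of $S$. In particular, $E$ lies over the finitely many prime divisors with reducible preimage.

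Let $T$ be a very ample divisor on $Y$ if $S=\mathbb P^1$, and the pullback of a very ample divisor on $S$ otherwise. Zariski's lemma on a general surface in $|T|$ gives $TE^2\le-c_0|E|^2$, where $c_0>0$ is fixed and $|E|$ is the largest coefficient. Also $T\cdot E\cdot\pi^*B=0$. Since $gM$ is movable,
$$0\le T\cdot E\cdot gM\le C_0|E|\sum a_j-c_0|E|^2$$
for a fixed $C_0$. This bounds $|E|$. ∎

Call a sequence in $V$ *tame* if infinitely many of its terms lie in $\operatorname{Bir}(X)\cdot\Pi$ for a single effective polyhedral cone $\Pi$. To prove tameness we may pass to a subsequence, rescale the terms, and move each term by $\operatorname{Bir}(X)$.

**Proposition 8.** *A sequence of big movable classes $M_i$ with $\operatorname{vol}(M_i)\to\infty$ is tame in each of the following cases.*

- **(a)** *$M_i\cdot H\cdot F$ is bounded, where $F$ is the fibre of a fixed fibration $Y\to\mathbb P^1$ and $H$ is an ample divisor on $Y$.*
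- **(b)** *$M_i\cdot\gamma_i$ is bounded for some elliptic classes $\gamma_i$.*
- **(c)** *$M_i^2\cdot F$ is bounded, where $F$ is the fibre of a fixed fibration $Y\to\mathbb P^1$.*

*In (a) and (c), intersections are computed on $Y$.*

*Proof of (a).* By Lemma 7, $g_iM_i=\sum_j a_{ij}P_j+E_i+b_iF$. Each $g_i^{-1}p_j$ has $H$-degree at least $1$, so $\sum_ja_{ij}\le M_iHF$. Hence the $a_{ij}$ and $E_i$ are bounded. Since the volumes tend to infinity, $b_i>0$ for large $i$. Then $g_iM_i$ lies in the cone spanned by $F$, the $P_j$ and finitely many fibre components.

*Proof of (b).* By Proposition 5 and Lemma 6, we may assume that $\gamma_i=\gamma$ is the fibre class of a fixed good fibration $\pi:Y\to S$. Rescale so that $M_i\cdot\gamma=1$. The volumes still tend to infinity.

Let $R$ be a relatively movable class with $R\cdot\gamma=1$. Define $\beta(R)\in N^1(S)_{\mathbb R}$ by
$$\beta(R)\cdot e=\tfrac12R^2\cdot\pi^*e\qquad(e\in N^1(S)_{\mathbb R}),$$
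where the right side is computed on a model over $S$ on which $R$ is relatively nef. By the negativity lemma, the choice of model does not matter. The map $\beta$ has the following properties.

- It is equivariant for the group $G$ of Proposition 5, and $\beta(R+\pi^*B)=\beta(R)+B$.
- It is bounded on bounded sets. Indeed, after adding a fixed ample class from $S$, such a set lies in a compact subset of the big cone. So finitely many models suffice, by (R1).
- If $R$ is big and movable, then $\beta(R)$ is big. Indeed, on the chosen model write $R=A+E$ with $A$ ample and $E$ effective. For nef $e\ne0$,
$$R^2\pi^*e\ge RA\,\pi^*e\ge A^2\pi^*e>0 .$$

By Proposition 5, we can move $M_i$ so that $\beta(M_i)\in\Sigma$. Now apply Lemma 7, which does not change $\beta(M_i)$. In (4) we have $\sum a_j\le M_i\cdot\gamma=1$, so $M_i$ differs from a pullback by a bounded class. The first two properties give
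$$M_i=\pi^*\beta(M_i)+O(1).$$

Expand $\beta(M_i)$ with nonnegative coefficients in the nonzero effective generators $N_j$ of $\Sigma$. Pass to a subsequence and absorb the bounded coefficients into the error. We get
$$M_i=\pi^*B_i+R_i,\qquad B_i=\sum_{j\in I}b_{ij}N_j,$$
where all $b_{ij}\to\infty$, $R_i\to R$ and $R\cdot\gamma=1$. The set $I$ is nonempty because the volumes are unbounded. Let $P$ be the positive part of the Zariski decomposition of $N=\sum_{j\in I}N_j$, and let $H$ be ample on $Y$.

If $P=0$, the support of $N$ is negative definite. This is impossible, because movability gives
$$0\le M_i\cdot\pi^*B_i\cdot H=(H\cdot\gamma)B_i^2+O(|B_i|).$$

If $P^2>0$, then $R+m\pi^*N$ is big for some $m$, so it has a neighbourhood inside an effective polyhedral cone. Tameness follows from
$$M_i=(R_i+m\pi^*N)+\sum_{j\in I}(b_{ij}-m)\pi^*N_j .$$

If $P\ne0$ and $P^2=0$, then $P$ is semiample by abundance on $(S,\Delta)$. It defines a contraction $S\to\mathbb P^1$, for which the $N_j$ are vertical since $P\cdot N=0$. For the fibre $F$ of $Y\to\mathbb P^1$, the numbers $M_iHF=R_iHF$ are bounded. So (a) applies.

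*Proof of (c).* By Lemma 7, assume that $M_i|_{Y_\eta}=\sum_ja_{ij}p_j$. If the coefficients are bounded, apply (a). Otherwise $a_{ij}\to\infty$ for some $j$ along a subsequence. Since all the $p_k$ are nef,
$$a_{ij}^2\,p_j^2\le a_{ij}(M_i\cdot p_j)\le M_i^2F .$$
Hence $p_j^2=0$ and $M_i\cdot p_j\to0$.

The nef effective divisor $p_j$ defines a genus one fibration of $Y_\eta$. This gives a rational map from $Y$ to a surface that is a morphism near its general fibre. By Lemma 1, the class $\gamma$ of that fibre is elliptic. As $M_i\cdot\gamma\to0$, case (b) applies. ∎

## 7. Proof of Theorem A

**Proposition 9.** *The sequence $M_i$ of Proposition 3 is tame.*

*Proof.* Apply Proposition 4 with $a$ fixed. If its second alternative holds infinitely often, use Proposition 8(b). Otherwise there are nonzero effective movable integral classes $N_i$ with $M_i^2N_i$ bounded.

The form $\langle e,f\rangle=efH$ on $X$ has signature $(1,\rho-1)$, and $\langle N_i,N_i\rangle\ge0$. If $d>0$, then $\langle D,N_i\rangle$ is bounded. If $d=0$, then $\langle H,N_i\rangle$ is bounded. In either case $N_i$ has bounded pairing with a fixed vector of positive square. So the $N_i$ are bounded, and we may assume that $N_i=N$ is constant.

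Since $M_i^3$ grows like $x_i$, criterion (2) shows that $M_i-\lambda x_iN$ is big for some fixed $\lambda>0$. Hence $D-\lambda N$ is pseudoeffective. Since $D$ is not big, convexity shows that $D+mN$ is not big for any $m\ge0$. Thus $N$ defines a fibration $\pi:Y\to S$, and $D$ is not big on its general fibre.

If $\pi$ is elliptic, then $D\cdot\gamma=0$. So $M_i\cdot\gamma$ is bounded, and Proposition 8(b) applies.

Suppose that $S=\mathbb P^1$, with general fibre $F$. The movable class $D$ is nef on the generic fibre and is not big there, so $D^2F=0$ on $Y$. If $d>0$, then
$$M_i^2F=2DHF+x_i^{-2}H^2F$$
is bounded, and Proposition 8(c) applies. If $d=0$, boundedness of $M_i^2N$ on $X$ forces $\langle D,N\rangle=0$. By the Hodge index theorem $D$ is then proportional to $N$, hence to $F$, and Proposition 8(a) applies. ∎

Now assume that $\operatorname{Aut}(X)$ acts on $V$ through a finite group.

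**Lemma 10.** *A tame sequence of ample classes on $X$ has infinitely many terms in one effective polyhedral subcone of $\operatorname{Nef}(X)$.*

*Proof.* Suppose that $g_iM_i\in\Pi$. By (R1), after passing to a subsequence, $g_i\operatorname{Amp}(X)=g\operatorname{Amp}(X)$ for a fixed $g$. Then $g^{-1}g_i\in\operatorname{Aut}(X)$. Passing to a further subsequence, we may assume that all $g_i$ act on $V$ as $g_1$ does. The $M_i$ then lie in $g_1^{-1}\Pi\cap\operatorname{Nef}(X)$, which is effective polyhedral by (R1). ∎

**Proof of Theorem A.** We first prove the local statement. Let $D$ be nef with $c_2\cdot D>0$. If $D$ is big, it has a neighbourhood inside an effective polyhedral cone, and (R1) applies.

Assume that $D^3=0$. Since $M_i/x_i\to D$, Proposition 9 and Lemma 10 show that $D$ lies in an effective polyhedral subcone of $\operatorname{Nef}(X)$. So $D$ is semiample, and is pulled back from the base of a fibration of $X$.

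Enumerate the effective nef integral classes, and let $\Pi_i$ be the cone spanned by the first $i$ of them. We claim that
$$\operatorname{Nef}(X)\subset\Pi_k+\mathbb RD\quad\text{for some }k. \tag{5}$$

Suppose not. The cones $\Pi_i+\mathbb RD$ are closed, so we can choose ample classes $R_i\notin\Pi_i+\mathbb RD$ of norm one. Choose $\lambda_i>0$ with $(\lambda_iD+R_i)^3\to\infty$. These ample classes have bounded degree on the fibres of the fibration defined by $D$. By Proposition 8(a) or (b) and Lemma 10, infinitely many of them lie in a single $\Pi_k$. For $i\ge k$ this contradicts the choice of $R_i$, and (5) follows.

Increase $k$ so that $D\in\Pi_k$. A polyhedral cone containing $D$ agrees near $D$ with its sum with $\mathbb RD$. By (5), $\operatorname{Nef}(X)$ therefore agrees with $\Pi_k$ near $D$. The generators of $\Pi_k$ are semiample by (R1). This proves the local statement.

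Finally, suppose that $c_2$ is positive on $\operatorname{Nef}(X)\setminus\{0\}$. Only finitely many ample integral classes have a given $c_2$-degree. Applying this to a basis of ample classes shows that $\operatorname{Aut}(X)$ acts on $V$ through a finite group. The local statement thus holds at every point of the compact slice $\operatorname{Nef}(X)\cap\{c_2=1\}$. Hence $\operatorname{Nef}(X)$ is a finite union of effective polyhedral subcones, and it is spanned by their generators. ∎

**Proof of the Corollary.** By [O2], $\operatorname{Aut}(X)$ is finite. A boundary ray on which $c_2$ is positive is rational by Theorem A. Any other boundary ray lies on the rational line $c_2^\perp$. ∎

## References

- [DF] S. Diverio, A. Ferretti, *On a conjecture of Oguiso about rational curves on Calabi–Yau threefolds*, Comment. Math. Helv. 89 (2014).
- [EKL] L. Ein, O. Küchle, R. Lazarsfeld, *Local positivity of ample line bundles*, J. Differential Geom. 42 (1995).
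- [FHS] S. Filipazzi, C. Hacon, R. Svaldi, *Boundedness of elliptic Calabi–Yau threefolds*, J. Eur. Math. Soc. 27 (2025).
- [G] M. Gross, *A finiteness theorem for elliptic Calabi–Yau threefolds*, Duke Math. J. 74 (1994).
- [HK] J.-M. Hwang, J. Keum, *Seshadri-exceptional foliations*, Math. Ann. 325 (2003).
- [HW] D. R. Heath-Brown, P. M. H. Wilson, *Calabi–Yau threefolds with $\rho>13$*, Math. Ann. 294 (1992).
- [JJZ] X. Jiang, J. Jiao, M. Zhu, *Boundedness of polarized log Calabi–Yau fibrations with bounded bases*, J. Eur. Math. Soc. (2026), arXiv:2504.05243.
- [K] Y. Kawamata, *On the cone of divisors of Calabi–Yau fiber spaces*, Internat. J. Math. 8 (1997).
- [KMM] S. Keel, K. Matsuki, J. McKernan, *Log abundance theorem for threefolds*, Duke Math. J. 75 (1994).
- [Kü] M. Kühnel, *Calabi–Yau-threefolds with Picard number $\rho(X)=2$ and their Kähler cone I*, arXiv:math/0110054.
- [La] R. Lazarsfeld, *Positivity in Algebraic Geometry I, II*, Springer, 2004.
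- [Li] Z. Li, *On the relative Morrison–Kawamata cone conjecture (II)*, arXiv:2309.04673.
- [LS] H. Liu, R. Svaldi, *Rational curves and strictly nef divisors on Calabi–Yau threefolds*, Doc. Math. 27 (2022).
- [O1] K. Oguiso, *On algebraic fiber space structures on a Calabi–Yau 3-fold*, Internat. J. Math. 4 (1993).
- [O2] K. Oguiso, *Automorphism groups of Calabi–Yau manifolds of Picard number 2*, J. Algebraic Geom. 23 (2014).
- [OP] K. Oguiso, T. Peternell, *Calabi–Yau threefolds with positive second Chern class*, Comm. Anal. Geom. 6 (1998).
- [P] T. Peternell, *Calabi–Yau manifolds and a conjecture of Kobayashi*, Math. Z. 207 (1991).
- [S1] D. Serebrennikov, *Constructible properties of minimal models*, arXiv:2611.25693.
- [S2] D. Serebrennikov, *Constructibility aspects of the cone conjecture*, arXiv:2604.27303.
- [SC] V. Shokurov, S. R. Choi, *Geography of log models: theory and applications*, Cent. Eur. J. Math. 9 (2011).
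- [Sz] B. Szendrői, *Some finiteness results for Calabi–Yau threefolds*, J. London Math. Soc. 60 (1999).
- [T] B. Totaro, *The cone conjecture for Calabi–Yau pairs in dimension 2*, Duke Math. J. 154 (2010).
- [W1] P. M. H. Wilson, *Calabi–Yau manifolds with large Picard number*, Invent. Math. 98 (1989).
- [W2] P. M. H. Wilson, *Minimal models of Calabi–Yau threefolds*, Contemp. Math. 162 (1994).
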